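\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]

\begin{document}
\title{\bf A Cut Finite Element Method for Curvature Driven Interfaces that Converges Through Topological Changes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyze a cut finite element method for a sharp interface that moves by its mean curvature and is carried by a given bulk velocity. The interface velocity is computed with stabilized elements of degree $k$ on a fixed background mesh, and remnants below the mesh scale are removed. We prove that the computed interface stays between the levels $\pm Ch^{k/(k+2)}|\log h|$ of the viscosity solution. The estimate holds in every dimension, for every bounded open initial set, and through all singularities of the flow. It does not rely on a discrete maximum principle. We also bound the condition number and the number of time steps.
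\end{abstract}

\section{Introduction}

A main reason for letting an interface cut through a fixed mesh is that the interface may move and change its topology. This is the motivation that Burman, Hansbo, Larson, and Zahedi \cite{BHLZ} give for their cut finite element method for bulk-surface problems, which builds on the trace method of \cite{ORG}. Their analysis takes a smooth surface and an accurate approximation of it as given. When surface tension drives the motion, the surface is itself an unknown and it does not stay smooth. One then wants to know whether the computation still follows the right interface after a neck has pinched off.

We study this question for the basic model of such motion, mean curvature flow with transport. Parametric finite element methods for this flow go back to Dziuk \cite{Dz}. They converge as long as the flow is smooth, see \cite{KLL,LT}. A numerical surgery that continues the computation was proposed in \cite{Kov}. Cut elements were used to compute curvature vectors and minimal surfaces in \cite{HLZ,CHL}, and the recent analyses \cite{BL,FLO} treat cut methods for smooth interfaces whose motion depends on the solution. Olshanskii and Reusken \cite{OR} allow certain topological changes, for a prescribed domain.

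Beyond singularities the available error estimates concern schemes that obey a comparison principle. Deckelnick \cite{De} proved an algebraic rate for the difference scheme of Crandall and Lions \cite{CL}. Nochetto and Verdi \cite{NV} treated a diffuse interface method on weakly acute meshes, and their estimate near regular points corresponds to the order $h^{1/2}$. See \cite{DDE} for a survey. To our knowledge, no sharp interface finite element method, fitted or unfitted, was known to converge past the first singularity.

In this paper we prove such a result, with a rate. The method has three ingredients: Dziuk's weak form of the curvature vector, posed in the background finite element space; a full gradient stabilization as in \cite{BHLMZ}, with a different scaling and with higher derivatives; and a local removal of thin remnants. We show that the computed domain satisfies
\[
\{w(\cdot,t)\ge \delta\}\subset\Omega_h(t)\subset\{w(\cdot,t)>-\delta\},
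\qquad \delta=Ch^{k/(k+2)}|\log h|,
\]
where $w$ is the viscosity solution of the level set equation. The constant does not depend on the regularity of the interface or on how it cuts the mesh. The exponent exceeds $1/2$ for $k\ge3$ and tends to $1$, which is the largest exponent possible in an estimate of this kind for the method.

Several ideas come from the theory of weak solutions. Brakke \cite{Br} and Kim and Tonegawa \cite{KT} construct flows by alternating motion by a mollified curvature with modifications that reduce area. See also \cite{BLMS} for time discrete flows of general varifolds. Ilmanen \cite{Il} proved that a Brakke flow stays inside the level set flow by weighting the area with a function of the distance to a barrier, see also \cite{AS}. These results are qualitative. To get a rate we exploit that the inequality required of the weight is convex, a structure that also underlies \cite{ST}. The weight may therefore be mollified, as in Krylov's analysis of schemes for Bellman equations \cite{Kr}. It can then be inserted in the Galerkin equations by superapproximation \cite{NS}, and the stabilization absorbs the commutators.

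The scope of the result is limited in two ways. First, $h$ is the size of the mesh for the velocity. The interface is transported exactly, or up to a small tolerance, and we do not cover its reinterpolation on the same mesh in every step. Second, the bulk velocity is given. We do not treat feedback from bulk or surface concentrations, or a normal forcing that makes components collide.

Section 2 states the continuous problem and Section 3 the method. Section 4 contains the error estimates. In Section 5 we bound the condition number, and in the Appendix we show that the size of the interface representation can be kept polynomial in $h^{-1}$.

\section{The Continuous Problem}

\subsection{Strong and Weak Form}

Let $\Omega(t)\subset\bbR^d$, $d\ge2$, be bounded, with boundary $\Gamma(t)$ and exterior unit normal $n$. The normal velocity of $\Gamma(t)$ is required to be
\begin{equation}\label{eq:strong}
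V=(\Delta_\Gamma x+b)\cdot n
\end{equation}
Here $\Delta_\Gamma x$ is the mean curvature vector and $b:\bbR^d\times[0,\infty)\to\bbR^d$ is bounded and Lipschitz continuous with constant $L$. The field $b$ may represent a bulk flow. It may also represent a given variable surface tension $\sigma$, through $b=-\nabla\log\sigma$. On a smooth surface the velocity $v=\Delta_\Gamma x+b$ satisfies
\begin{equation}\label{eq:weak}
(v,X)_\Gamma=-\int_\Gamma\Div_\Gamma X+(b,X)_\Gamma
\end{equation}
for all Lipschitz vector fields $X$.

\subsection{Level Set Form}

For a hyperplane $S$ through the origin let $\nabla_S$ be the projection of the gradient onto $S$, and let $\tr_S$ be the trace of a quadratic form restricted to $S$. Let $w_0$ be $1$-Lipschitz and equal to a negative constant outside a ball, with $\Omega(0)=\{w_0>0\}$. Every bounded open set is obtained in this way from a truncated signed distance function. The problem
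\begin{equation}\label{eq:levelset}
w_t+b\cdot\nabla w=\tr_{(\nabla w)^\perp}D^2w,\qquad w(\cdot,0)=w_0
\end{equation}
has a unique viscosity solution that is bounded and uniformly continuous on bounded time intervals, see \cite{ES,CGG,BSS,Gi}. We set $\Omega(t)=\{w(\cdot,t)>0\}$. This evolution agrees with \eqref{eq:strong} while it is smooth and continues it for all time.

We use two standard properties. Let $Z\subset\bbR^d\times[0,\infty)$ be one of the closed sets $\{w\ge c\}$ or $\{w\le c\}$, with time slices $Z(t)$. The indicator function of $Z$ is a viscosity subsolution of \eqref{eq:levelset}, see \cite{BSS}. Thus, if a smooth function $\zeta$ has a local minimum relative to $Z$ at $(y,s)$, with $s>0$ and $\nabla\zeta(y,s)\ne0$, then
\begin{equation}\label{eq:Zvisc}
\zeta_t+b\cdot\nabla\zeta\le\tr_{(\nabla\zeta)^\perp}D^2\zeta\qquad\text{at }(y,s)
\end{equation}
Moreover, comparison with shrinking balls gives
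\begin{equation}\label{eq:Zspeed}
\dist(y,Z(t))\le C(s-t)^{1/2},\qquad y\in Z(s),\quad 0\le s-t\le1
\end{equation}
where $C$ depends only on $d$ and $\|b\|_{L^\infty}$.

We fix a final time $T$ and a polynomial degree $k\ge1$. The constants $C$, and those implied by $\lesssim$ and $\sim$, may depend on $d$, $k$, $T$, $L$, $\|b\|_{L^\infty}$, and the regularity of the mesh. They do not depend on $h$, on the time step, or on the interface. The threshold for ``small enough $h$'' may also depend on the ball and the negative constant in the assumption on $w_0$.

\section{The Finite Element Method}

\subsection{Approximation of the Domain}

A discrete domain $\Omega_h$ is a bounded set of finite perimeter, and null sets are disregarded. We denote by $\Gamma_h$ the support of its perimeter measure. Integrals over $\Gamma_h$, and areas such as $|\Gamma_h\cap K|$, refer to this measure. For $k=1$ all domains may be taken to be polyhedra. We refer to \cite{Ma} for the isoperimetric, coarea, and area formulas used below.

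We call $\Omega_h$ and its complement the two phases. Cover $\bbR^d$ by a grid of cubes of side $h$. A grid cube is \emph{pure} if it is contained in one phase, and \emph{mixed} otherwise. For a grid cube $Q$ with center $z$ let $Q_r=z+(-r,r)^d$. Thus $Q=Q_{h/2}$, and $Q^*=Q_{3h/2}$ consists of $Q$ and its neighbors. Let $c_0=3^{-d}\omega_d<1$, where $\omega_d$ is the volume of the unit ball.

\paragraph{Cleaning.} As long as there is a mixed cube $Q$ and a phase $P$ with $|P\cap Q^*|\le c_0h^d$, choose $r\in(h/2,3h/2)$ such that
\begin{equation}\label{eq:cut}
|P\cap\partial Q_r|\le\tfrac12\Per(P;Q_r)
\end{equation}
and transfer $P\cap Q_r$ to the other phase. Here $\Per(P;Q_r)$ is the perimeter of $P$ inside $Q_r$. We choose $r$ outside the null set of radii for which the usual formulas for the perimeters of $P\cap Q_r$ and $P\setminus Q_r$ fail.

\medskip
This is the step in which the topology changes. The next lemma is an algorithmic form of the classical density argument for perimeter minimizers.

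\begin{lem}\label{lem:clean}
The cleaning is well defined, terminates, and does not alter pure cubes. It does not increase $\int_{\Gamma_h}\psi$ for any continuous $\psi>0$ that satisfies $\sup_{Q^*}\psi\le2\inf_{Q^*}\psi$ for all $Q$. After cleaning it holds
\begin{equation}\label{eq:density}
|\Gamma_h\cap B(x,2\sqrt d\,h)|\gtrsim h^{d-1}\qquad\forall x\in\Gamma_h
\end{equation}
\end{lem}

\begin{proof}
Let $U(r)=|P\cap Q_r|$. Then $U(h/2)>0$ and $U'(r)=|P\cap\partial Q_r|$ for almost every $r$. If \eqref{eq:cut} failed for almost every $r$, the isoperimetric inequality would give
\[
d\,\omega_d^{1/d}U^{(d-1)/d}\le\Per(P;Q_r)+U'\le3U'
\]
Then $(U^{1/d})'\ge\omega_d^{1/d}/3$ and $U(3h/2)>c_0h^d$, a contradiction. Hence $r$ can be chosen.

Since $c_0<1$, no grid cube in $Q^*$ is contained in $P$. Pure cubes are therefore unchanged. The cube $Q$ becomes pure, so the number of mixed cubes decreases and the process terminates. Each operation removes the area $\Per(P;Q_r)$ and creates at most half of that area, both within $Q^*$. This proves the statement about $\psi$.

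Finally let $x\in\Gamma_h$ after cleaning. Among the cubes whose closure contains $x$ there is either a mixed one, or two pure ones of different phases. In both cases each phase has volume at least $c_0h^d$ in $B(x,2\sqrt d\,h)$. The relative isoperimetric inequality gives \eqref{eq:density}.
\end{proof}

\subsection{Finite Element Spaces}

Let $\mcK_{0,h}$ be a quasiuniform conforming mesh of $\bbR^d$, consisting of closed shape regular simplices of diameter at most $h$. Let $V_{0,h}$ be the space of continuous vector fields that are piecewise polynomial of degree $k$. Given $\Gamma_h$, the active mesh is
\[
\mcK_h=\{K\in\mcK_{0,h}:K\cap\Gamma_h\ne\emptyset\}
\]
and $V_h$ is the restriction of $V_{0,h}$ to the union of its elements. We extend functions in $V_h$ to $\bbR^d$ by setting the remaining nodal values to zero. The Lagrange interpolant into $V_h$ is denoted by $\pi_h$.

\subsection{The Finite Element Method}

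We introduce the length
\begin{equation}\label{eq:lambda}
\lambda=h^{k/(k+2)},\qquad\text{so that}\qquad (h/\lambda)^k=\lambda^2
\end{equation}
and the stabilization $s_h=\sum_{K\in\mcK_h}s_K$, where
\begin{equation}\label{eq:stab}
s_K(v,X)=\frac{a_K}{|K|}\sum_{j=0}^k\lambda^{2j+2}(D^jv,D^jX)_K,
\qquad a_K=h^{d-1}+|\Gamma_h\cap K|
\end{equation}
We have $a_K/|K|\sim h^{-1}$ unless the surface folds many times inside $K$.

The initial domain $\Omega_h^0$ is obtained by cleaning the set where the piecewise linear interpolant of $w_0$ is positive. Note that $|\Gamma_h^0|\le C_0h^{-1}$, with $C_0$ depending on the ball, since each element contributes at most one planar piece before cleaning. Let $t_0=0$ and fix a parameter $\gamma>0$. Given $\Omega_h^m$ at time $t_m$, a time step consists of the following parts.

\paragraph{Solve.} With $\Gamma_h=\Gamma_h^m$, find $v=v^m\in V_h$ such that
\begin{equation}\label{eq:fem}
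(v,X)_{\Gamma_h}+s_h(v,X)=-\int_{\Gamma_h}\Div_{\Gamma_h}X+(b_h^m,X)_{\Gamma_h}\qquad\forall X\in V_h
\end{equation}
Here $b_h^m$ is any continuous field with $\|b_h^m-b(\cdot,t_m)\|_{L^\infty}\le\lambda$. The form on the left is positive definite, so $v^m$ is uniquely determined.

\paragraph{Move.} Set
\begin{equation}\label{eq:step}
\tau_m=\gamma\min\big(\lambda^4,\,h/\|v^m\|_{L^\infty}\big),\qquad t_{m+1}=t_m+\tau_m,\qquad\Phi_m(x)=x+\tau_mv^m(x)
\end{equation}
For small $\gamma$ an inverse inequality gives $\tau_m\|\nabla v^m\|_{L^\infty}\le1/2$. Then $\Phi_m$ is a bi-Lipschitz map of $\bbR^d$ that moves points by at most $h$. Let $\widehat\Omega=\Phi_m(\Omega_h^m)$. More generally, $\widehat\Omega$ may be any discrete domain that agrees with $\Phi_m(\Omega_h^m)$ at distance larger than $h$ from $\Phi_m(\Gamma_h^m)$ and whose boundary $\widehat\Gamma$ satisfies
\begin{equation}\label{eq:tol}
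\int_{\widehat\Gamma}\psi\le\int_{\Phi_m(\Gamma_h^m)}\psi+\tau_mh^{d+1}\|\psi\|_{W^{1,\infty}}\qquad\text{for all }0\le\psi\in W^{1,\infty}(\bbR^d)
\end{equation}

\paragraph{Clean.} Let $\Omega_h^{m+1}$ be the result of cleaning $\widehat\Omega$.

\medskip
We write $\Omega_h(t)=\Omega_h^m$ and $\Gamma_h(t)=\Gamma_h^m$ for $t_m\le t<t_{m+1}$.

\section{A Priori Error Estimates}

\paragraph{Outline of the proof.} We show that $\Gamma_h$ never reaches the sets $\{w\ge\delta\}$ and $\{w\le-\delta\}$. For each of them we construct a smooth weight $\psi$ that decays exponentially away from the set, on a length $\ell\sim\lambda$. The weight satisfies a differential inequality for \emph{every} hyperplane, so no information about the discrete normal is needed. Testing \eqref{eq:fem} with $\pi_h\nabla\psi$ and $\pi_h(\psi v)$ shows that the weighted area of $\Gamma_h$ grows by at most a constant factor. It is initially a high power of $h$. By the density bound \eqref{eq:density}, it would be much larger if a single point of $\Gamma_h$ came close to the set.

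\subsection{Construction of the Weight}

Let $Z$ be as in Section 2.2, with $Z(0)\ne\emptyset$, and let $0<\ell\le1$ satisfy $\ell\|b\|_{L^\infty}\le1$. Define $F(z)=(1+|z|^2/\ell^2)^{1/2}$ and
\begin{equation}\label{eq:G}
G(x,t)=\min\big\{F(x-y)+d\,\ell^{-2}(t-s):(y,s)\in Z,\ s\le t\big\}
\end{equation}
We have $|\nabla F|\le\ell^{-1}$ and $0\le D^2F\le\ell^{-2}F^{-1}I$. Furthermore,
\begin{equation}\label{eq:Gosc}
|G(x,t)-G(x',t')|\lesssim\ell^{-1}\big(|x-x'|+|t-t'|^{1/2}\big),\qquad|t-t'|\le\ell^2
\end{equation}
Indeed, the dependence on $x$ is clear, and for $t\le t'$ we have $G(x,t')\le G(x,t)+d\,\ell^{-2}(t'-t)$. For the opposite bound take a minimizer $(y,s)$ for $G(x,t')$. If $s\le t$ it is admissible for $G(x,t)$. Otherwise we replace it by a point of $Z(t)$, using \eqref{eq:Zspeed}.

\begin{lem}\label{lem:G}
Let a smooth function $\varphi$ touch $G$ from below at $(x,t)$, where $t>0$ and $G(x,t)>5$. Then at this point $|\nabla\varphi|\le\ell^{-1}$, and for every hyperplane $S$ it holds
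\begin{equation}\label{eq:Gvisc}
\varphi_t+b\cdot\nabla\varphi-\tr_SD^2\varphi+\tfrac12|\nabla_S\varphi|^2+LG\ge0
\end{equation}
\end{lem}

\begin{proof}
Let $(y,s)$ be a minimizer in \eqref{eq:G}. Varying $x$ alone we obtain $\nabla\varphi=\nabla F(x-y)$ and $D^2\varphi\le\ell^{-2}I$.

If $s<t$ we may also vary $t$, which gives $\varphi_t=d\,\ell^{-2}$. The first three terms in \eqref{eq:Gvisc} then add up to at least $\ell^{-2}(d-1-(d-1))=0$.

Now let $s=t$, so that $G=F(x-y)>5$ and $\nabla\varphi\ne0$. Let $S'=(x-y)^\perp$, and let $\vartheta\in[0,\pi/2]$ be the angle between $S'$ and $S$. Let $R$ be the rotation by $\vartheta$, in the plane of the two normals, that maps $S'$ onto $S$. Define
\[
\zeta(y',s')=F\big(x-y+(R-I)(y'-y)\big)-\varphi\big(x+R(y'-y),s'\big)
\]
With $x'=x+R(y'-y)$ we have $\varphi(x',s')\le G(x',s')\le F(x'-y')$ for $(y',s')\in Z$ near $(y,t)$. Hence $\zeta$ has a local minimum relative to $Z$ at $(y,t)$. There
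\[
\zeta_t=-\varphi_t,\qquad\nabla\zeta=(R-I)^T\nabla F-R^T\nabla\varphi=-\nabla\varphi,\qquad(\nabla\zeta)^\perp=S'
\]
Choose an orthonormal basis of $S'$ in which $R$ fixes all vectors but one. For that vector $\xi$ we have $|(R-I)\xi|^2=2-2\cos\vartheta\le2\sin^2\vartheta$. Therefore
\[
\tr_{S'}D^2\zeta\le\frac{2\sin^2\vartheta}{\ell^2G}-\tr_SD^2\varphi
\]
and \eqref{eq:Zvisc} yields
\[
\varphi_t+b(y,t)\cdot\nabla\varphi-\tr_SD^2\varphi\ge-\frac{2\sin^2\vartheta}{\ell^2G}
\]
Since $G>5$, we also have
\[
\tfrac12|\nabla_S\varphi|^2=\frac{(G^2-1)\sin^2\vartheta}{2\ell^2G^2}\ge\frac{2\sin^2\vartheta}{\ell^2G}
\]
Finally $|b(x,t)-b(y,t)|\,|\nabla\varphi|\le L|x-y|/\ell\le LG$, and \eqref{eq:Gvisc} follows.
\end{proof}

For a positive function $\psi$ and a hyperplane $S$ we define
\begin{equation}\label{eq:L}
\mcL_S\psi=\psi_t+b\cdot\nabla\psi-\tr_SD^2\psi+\frac{|\nabla_S\psi|^2}{2\psi}
\end{equation}

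\begin{lem}\label{lem:psi}
There is a smooth positive function $\psi$ on $\bbR^d\times[0,T+1]$ such that
\begin{gather}
\psi\sim\Psi:=\exp\big(-e^{Lt}\min(G,\ell^{-2})\big)\label{eq:psisize}\\
|\partial_t^iD^j\psi|\lesssim\ell^{-2i-j}\psi,\qquad2i+j\le k+4\label{eq:psider}\\
\mcL_S\psi\le C\psi\quad\text{for every hyperplane $S$, at all points where }G\ge C_1\label{eq:psisub}
\end{gather}
The constants, including $C_1\ge6$, are independent of $\ell$ and $Z$.
\end{lem}

\begin{proof}
Let $\rho\ge0$ be smooth, with unit mass and compact support in $B(0,1)\times(0,1)$, and set
\[
\psi(x,t)=\int\Psi(x+\ell y,t+\ell^2s)\,\rho(y,s)\,dy\,ds
\]
By \eqref{eq:Gosc} and the truncation at $\ell^{-2}$, the oscillation of $\log\Psi$ on each cylinder $B(x,\ell)\times[t,t+\ell^2]$ is bounded. This gives \eqref{eq:psisize} and \eqref{eq:psider}.

Lemma \ref{lem:G} remains true with $G$ replaced by $\min(G,\ell^{-2})$. Indeed, where the truncation is active, a function touching from below has a local maximum. Now let a smooth function $\chi$ touch $\Psi$ from above at a point where $t>0$ and $G>5$. Write $\chi=\exp(-e^{Lt}\varphi)$. Then $\varphi$ touches $\min(G,\ell^{-2})$ from below, $|\nabla\chi|\lesssim\chi/\ell$, and
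\[
\mcL_S\chi=-e^{Lt}\chi\Big(\varphi_t+L\varphi+b\cdot\nabla\varphi-\tr_SD^2\varphi+\tfrac12e^{Lt}|\nabla_S\varphi|^2\Big)\le0
\]

Fix $(x_0,t_0)$ with $G(x_0,t_0)\ge C_1$. For $C_1$ large enough, \eqref{eq:Gosc} shows that $G>5$ on the cylinder $B(x_0,\ell)\times(t_0,t_0+\ell^2)$. There $|b-b_0|\le2L\ell$, where $b_0=b(x_0,t_0)$. For every vector $e\in S$ we have
\[
e\cdot\nabla\chi-\tfrac12|e|^2\chi\le\frac{|\nabla_S\chi|^2}{2\chi}
\]
Thus, on the cylinder, $\Psi$ is a continuous viscosity subsolution of
\begin{equation}\label{eq:linear}
\Psi_t+(b_0+e)\cdot\nabla\Psi-\tr_SD^2\Psi-\big(\tfrac12|e|^2+C\big)\Psi\le0
\end{equation}
with $C$ independent of $e$ and $S$. This inequality is linear and degenerate elliptic, with constant coefficients. For such inequalities continuous viscosity subsolutions are subsolutions in the sense of distributions \cite{Is}. Hence the mollification $\psi$ satisfies \eqref{eq:linear} at $(x_0,t_0)$. The choice $e=\nabla_S\psi/\psi$, evaluated at that point, gives \eqref{eq:psisub}.
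\end{proof}

\subsection{Estimate of the Weighted Area}

We write $\mcL_{\Gamma_h}$ for \eqref{eq:L} with $S$ the tangent plane of $\Gamma_h$, which exists almost everywhere. In the next lemma $\psi_K$ is the value of $\psi(\cdot,t_m)$ at some point of $K\cap\Gamma_h^m$.

\begin{lem}\label{lem:area}
There are constants $\varepsilon,\gamma_0\in(0,1)$ with the following property. Let $\ell=\lambda/\varepsilon$ and $\gamma\le\gamma_0$, let $h$ be small enough, and let $\psi>0$ satisfy \eqref{eq:psider}. Then for $t_m\le T$ it holds
\begin{equation}\label{eq:area}
\int_{\Phi_m(\Gamma_h^m)}\psi(\cdot,t_{m+1})+\frac{\tau_m}{2}\sum_{K\in\mcK_h}\psi_Ks_K(v^m,v^m)
\le\int_{\Gamma_h^m}\Big((1+C\tau_m)\psi+\tau_m\mcL_{\Gamma_h^m}\psi\Big)(\cdot,t_m)
\end{equation}
\end{lem}

\begin{proof}
We omit the index $m$, write $\Gamma$ for $\Gamma_h^m$, and evaluate $\psi$ at $t_m$ unless stated otherwise. The constants in this proof do not depend on $\varepsilon$ or $\gamma$. Define
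\[
\mcA=\int_\Gamma\psi,\qquad\mcD=\int_\Gamma\psi|v|^2,\qquad\mcS=\sum_K\psi_Ks_K(v,v),\qquad N_K=\sum_{j=0}^k\lambda^j\|D^jv\|_{L^\infty(K)}
\]
Equivalence of norms on polynomials gives $s_K(v,v)\sim\lambda^2a_KN_K^2$. The weight varies by a bounded factor over distances of order $h$, so \eqref{eq:density} gives $\sum_K\psi_Ka_K\lesssim\mcA$. Hence
\begin{equation}\label{eq:basic}
\lambda^2\sum_K\psi_Ka_KN_K^2\sim\mcS,\qquad\lambda\sum_K\psi_Ka_KN_K\lesssim(\mcA\mcS)^{1/2}
\end{equation}
We also use $|\Gamma\cap K|\le a_K$ throughout.

The tangential Jacobian of $\Phi$ is $J=1+\tau\Div_\Gamma v+O(\tau^2|\nabla v|^2)$. Since $\tau|v|\le h\le\ell$ and $\tau\le\ell^2$, Taylor's formula and \eqref{eq:psider} give, almost everywhere on $\Gamma\cap K$,
\[
\psi(\Phi(x),t_m+\tau)J\le\psi+\tau\big(\psi_t+v\cdot\nabla\psi+\psi\Div_\Gamma v\big)+C\tau^2\psi_K\big(\lambda^{-4}+\lambda^{-2}N_K^2\big)
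\]
Using the area formula, $\tau\le\gamma\lambda^4$, and \eqref{eq:basic}, we obtain
\begin{align}
\int_{\Phi(\Gamma)}\psi(\cdot,t_m+\tau)\le{}&\mcA+\tau\int_\Gamma\psi_t+C\gamma\tau(\mcA+\mcS)\label{eq:expand}\\
&+\tau\bigg(\underbrace{\int_\Gamma v\cdot\nabla\psi}_{I}+\underbrace{\int_\Gamma\Div_\Gamma(\psi v)}_{II}+\underbrace{\int_\Gamma-v\cdot\nabla_\Gamma\psi}_{III}\bigg)\nonumber
\end{align}

\paragraph{Term $\boldsymbol I$.} Let $X=\pi_h\nabla\psi$. Since $h^k=\lambda^{k+2}\le\ell^{k+2}$, the interpolation estimate gives for $0\le j\le k$
\begin{equation}\label{eq:int1}
\|D^j(\nabla\psi-X)\|_{L^\infty(K)}\lesssim h^{k+1-j}\ell^{-k-2}\psi_K\le h^{1-j}\psi_K
\end{equation}
By \eqref{eq:lambda} we have
\begin{equation}\label{eq:scales}
\lambda^{j+1}h^{1-j}=(h/\lambda)^{k+1-j}\le1
\end{equation}
It follows that $\lambda^j\|D^jX\|_{L^\infty(K)}\lesssim\psi_K/\lambda$, and then $|s_h(v,X)|\lesssim(\mcA\mcS)^{1/2}$ by \eqref{eq:basic}. Equation \eqref{eq:fem} gives
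\[
I=(v,\nabla\psi-X)_\Gamma-s_h(v,X)-\int_\Gamma\Div_\Gamma X+(b_h,X)_\Gamma
\]
By \eqref{eq:int1} with $j=0$, and $h\le\lambda$, the first term is $\lesssim(\mcA\mcS)^{1/2}$. In the last two terms we may replace $X$ by $\nabla\psi$ at the cost $C\mcA$, again by \eqref{eq:int1}. We may replace $b_h$ by $b$ at the same cost, since $|b_h-b|\,|\nabla\psi|\lesssim\psi$. Thus
\begin{equation}\label{eq:I}
I\le\int_\Gamma\big(b\cdot\nabla\psi-\tr_\Gamma D^2\psi\big)+C\mcA+C(\mcA\mcS)^{1/2}
\end{equation}

\paragraph{Term $\boldsymbol{II}$.} Let $X=\pi_h(\psi v)$. On each element $D^{k+1}v=0$, so every term in $D^{k+1}(\psi v)$ contains a derivative of $\psi$. Therefore $|D^{k+1}(\psi v)|\lesssim\ell^{-1}\lambda^{-k}\psi_KN_K$. With \eqref{eq:lambda} we get the superapproximation estimate
\begin{equation}\label{eq:int2}
\|D^j(\psi v-X)\|_{L^\infty(K)}\lesssim\varepsilon\lambda h^{1-j}\psi_KN_K,\qquad0\le j\le k
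\end{equation}
The product rule and $h/\ell\le\lambda/\ell=\varepsilon$ give $\lambda^j|D^j((\psi-\psi_K)v)|\lesssim\varepsilon\psi_KN_K$. Combining this with \eqref{eq:int2} and \eqref{eq:scales}, we find
\[
\sum_{j=0}^k\lambda^j\|D^j(X-\psi_Kv)\|_{L^\infty(K)}\lesssim\varepsilon\psi_KN_K
\]
and hence $s_h(v,X)\ge(1-C\varepsilon)\mcS$. From \eqref{eq:int2} with $j=0,1$ and \eqref{eq:basic} we also obtain
\begin{gather*}
(v,X)_\Gamma\ge\mcD-C\varepsilon\mcS,\qquad\int_\Gamma\Div_\Gamma(\psi v-X)\lesssim(\mcA\mcS)^{1/2}\\
(b_h,X)_\Gamma\le\tfrac14\mcD+C\mcA+C(\mcA\mcS)^{1/2}
\end{gather*}
Equation \eqref{eq:fem} now gives
\begin{align}
II&=\int_\Gamma\Div_\Gamma(\psi v-X)-(v,X)_\Gamma-s_h(v,X)+(b_h,X)_\Gamma\nonumber\\
&\le-\tfrac34\mcD-(1-C\varepsilon)\mcS+C\mcA+C(\mcA\mcS)^{1/2}\label{eq:II}
\end{align}

\paragraph{Term $\boldsymbol{III}$.} The discrete velocity need not be normal to $\Gamma$, so this term does not vanish. Young's inequality gives
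\begin{equation}\label{eq:III}
III\le\tfrac12\mcD+\int_\Gamma\frac{|\nabla_\Gamma\psi|^2}{2\psi}
\end{equation}

We insert \eqref{eq:I}, \eqref{eq:II}, and \eqref{eq:III} in \eqref{eq:expand}, and use $C(\mcA\mcS)^{1/2}\le\mcS/4+C^2\mcA$. Choosing $\varepsilon$ and $\gamma_0$ so that $C(\varepsilon+\gamma_0)\le1/4$ proves \eqref{eq:area}.
\end{proof}

From now on $\ell=\lambda/\varepsilon$, $\gamma\le\gamma_0$ is fixed, and $h$ is small enough. We first check that the time steps do not accumulate at a singularity.

\begin{lem}\label{lem:steps}
For $t_m\le T$ we have $|\Gamma_h^m|\lesssim1+|\Gamma_h^0|$. The number of steps needed to pass the time $T$ is at most
\begin{equation}\label{eq:steps}
C_\gamma\Big(\lambda^{-4}+(1+|\Gamma_h^0|)^{1/2}\lambda^{-1}h^{-(d+1)/2}\Big)
\end{equation}
where $C_\gamma$ also depends on $\gamma$.
\end{lem}

\begin{proof}
Taking $\psi=1$ in \eqref{eq:area}, \eqref{eq:tol}, and Lemma \ref{lem:clean} gives
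\[
|\Gamma_h^{m+1}|+\tfrac12\tau_ms_h(v^m,v^m)\le(1+C\tau_m)|\Gamma_h^m|+\tau_m
\]
By Gr\"onwall's lemma, both $|\Gamma_h^m|$ and $\sum\tau_ms_h(v^m,v^m)$ are $\lesssim1+|\Gamma_h^0|$. There are at most $1+T/(\gamma\lambda^4)$ steps of length $\gamma\lambda^4$. In the other steps $\tau_m\|v^m\|_{L^\infty}=\gamma h$. Since $s_h(v,v)\gtrsim\lambda^2h^{d-1}\|v\|_{L^\infty}^2$, the sum over these steps satisfies
\begin{equation}\label{eq:invsteps}
\sum\tau_m^{-1}\lesssim\gamma^{-2}(1+|\Gamma_h^0|)\lambda^{-2}h^{-d-1}
\end{equation}
Their number is at most $(\sum\tau_m)^{1/2}(\sum\tau_m^{-1})^{1/2}$, which gives \eqref{eq:steps}.
\end{proof}

\subsection{Error Estimates}

\begin{thm}\label{thm:main}
Let $w$ be the viscosity solution of \eqref{eq:levelset}, and let $\Omega_h$ be computed by the method of Section 3.3 with $\gamma\le\gamma_0$. There is a constant $C$, independent of $w_0$, such that for small enough $h$ and
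\begin{equation}\label{eq:delta}
\delta=Ch^{k/(k+2)}|\log h|
\end{equation}
it holds
\begin{equation}\label{eq:main}
\{w(\cdot,t)\ge\delta\}\subset\Omega_h(t)\subset\{w(\cdot,t)>-\delta\},\qquad\Gamma_h(t)\subset\{|w(\cdot,t)|<\delta\}
\end{equation}
for all $0\le t\le T$.
\end{thm}

\begin{proof}
Set $\delta=2(d+1)\ell|\log h|$. Let $Z$ be $\{w\ge\delta\}$ or $\{w\le-\delta\}$. We call $\Omega_h$ the correct phase in the first case, and its complement in the second. If $Z(0)$ is empty, then $Z$ is empty by \eqref{eq:Zspeed} and there is nothing to prove. Otherwise let $G$ and $\psi$ be as in Section 4.1, and put $\mcA_m=\int_{\Gamma_h^m}\psi(\cdot,t_m)$.

\paragraph{The initial surface.} The linear interpolant differs from $w_0$ by at most $h$, and the cleaning does not alter pure cubes. Hence $Z(0)$ lies in the correct phase and $|w_0|\lesssim h$ on $\Gamma_h^0$. Since $w_0$ is $1$-Lipschitz, $\dist(\Gamma_h^0,Z(0))\ge\delta/2$. Thus
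\[
\min(G(\cdot,0),\ell^{-2})\ge(d+1)|\log h|\quad\text{on }\Gamma_h^0
\]
and \eqref{eq:psisize} gives $\mcA_0\lesssim h^{d+1}|\Gamma_h^0|\le C_0h^d$.

\paragraph{The surface avoids $\boldsymbol Z$.} We prove by induction that
\begin{equation}\label{eq:induct}
G(\cdot,t_m)\ge C_1\quad\text{on }\Gamma_h^m,\qquad t_m\le T
\end{equation}
This holds for $m=0$. Assume that it holds for all indices up to $m$, and that $t_{m+1}\le T$. We combine \eqref{eq:area} with \eqref{eq:psisub}, then use \eqref{eq:tol} with $\|\psi(\cdot,t)\|_{W^{1,\infty}}\lesssim\ell^{-1}\le h^{-1}$, and finally use Lemma \ref{lem:clean}. That lemma applies because $|\nabla\log\psi|\lesssim\ell^{-1}$ and $h/\ell\to0$. The result is
\[
\mcA_{i+1}\le(1+C\tau_i)\mcA_i+C\tau_ih^d,\qquad i\le m
\]
Hence $\mcA_{m+1}\lesssim(1+C_0)h^d$, with a constant independent of $m$. For $x\in\Gamma_h^{m+1}$ the density bound \eqref{eq:density} gives
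\[
h^{d-1}\psi(x,t_{m+1})\lesssim\mcA_{m+1}\lesssim(1+C_0)h^d
\]
By \eqref{eq:psisize}, $e^{LT}G(x,t_{m+1})\ge|\log h|-C-\log(1+C_0)$. For small enough $h$ this proves \eqref{eq:induct} for $m+1$. Since $G(x,t)\le F(x-y)$ for $y\in Z(t)$, and $C_1\ge6$, we conclude that
\begin{equation}\label{eq:gap}
\dist(\Gamma_h^m,Z(t_m))\ge5\ell
\end{equation}

\paragraph{The phase is correct.} Suppose that a neighborhood of $Z(t_m)$ lies in the correct phase at step $m$, as is the case for $m=0$. By \eqref{eq:gap}, so does the whole $5\ell$-neighborhood. Let $t_m\le t\le t_{m+1}$ and $y\in Z(t)$. By \eqref{eq:Zspeed},
\[
\dist(y,Z(t_m))\lesssim\tau_m^{1/2}\le\lambda^2
\]
which is less than $\ell$ for small $h$. Thus $B(y,4\ell)$ lies in the correct phase at step $m$. After the move, $B(y,4\ell-2h)$ lies in the correct phase. The cleaning does not alter pure cubes, so $B(y,\ell)$ lies in the correct phase at step $m+1$. This completes a second induction. Together with Lemma \ref{lem:steps}, it proves \eqref{eq:main} for all $t\le T$.
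\end{proof}

The zero level set of $w$ may develop interior, which reflects nonuniqueness of the motion. The level sets of $w$ are therefore the natural way to state an estimate for all initial sets. The next theorem converts \eqref{eq:main} into errors in volume, distance, and time.

\begin{thm}\label{thm:cons}
With $\delta$ as in \eqref{eq:delta}, and for small enough $h$, the following statements hold.
\begin{enumerate}
\item[(a)] At every time $t\le T$ at which $\{w(\cdot,t)=0\}$ has measure zero, $|\Omega_h(t)\triangle\Omega(t)|\to0$ as $h\to0$.
\item[(b)] For almost every $c$ near zero, the exact and discrete flows started from $w_0-c$ satisfy
\[
\int_0^T|\Omega_h(t)\triangle\Omega(t)|\,dt\le C_c\,\delta
\]
\item[(c)] At every time $t\le T$, before or after singularities, at which $w(\cdot,t)$ is $C^1$ with nonzero gradient near its zero set, the Hausdorff distance between $\Gamma_h(t)$ and $\Gamma(t)$ is at most $C_t\,\delta$.
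\item[(d)] Let $b=0$, let $\Gamma(0)$ be smooth and strictly mean convex, and let $w_0$ be its truncated signed distance function. Then there is $C_\Gamma$, depending on $\Gamma(0)$, such that
\[
\Omega(t+C_\Gamma\delta)\subset\Omega_h(t)\subset\Omega(t-C_\Gamma\delta),\qquad C_\Gamma\delta\le t\le T
\]
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq:main}, $\Omega_h(t)\triangle\Omega(t)$ is contained in the bounded set $\{|w(\cdot,t)|\le\delta\}$. This gives (a).

For (b), note that $w-c$ is the solution with data $w_0-c$. The measure
\[
\nu(I)=|\{(x,t):0<t<T,\ w(x,t)\in I\}|
\]
is finite near zero, and the error is at most $\nu([c-\delta,c+\delta])$. By the differentiation theorem for measures this is $O(\delta)$ for almost every $c$.

In the situation of (c), the set $\{|w(\cdot,t)|\le\delta\}$ lies within $O(\delta)$ of $\Gamma(t)$. Conversely, within $O(\delta)$ of each point of $\Gamma(t)$ there are points with $w\ge\delta$ and points with $w\le-\delta$. The segment between two such points meets $\Gamma_h(t)$.

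For (d), the level sets of $w$ near zero are, on a fixed initial time interval, the classical flows of the surfaces parallel to $\Gamma(0)$. They move inward with a speed bounded from below. Hence, for a suitable $C_\Gamma$,
\[
\{w(\cdot,C_\Gamma\delta)>0\}\subset\{w_0>\delta\},\qquad\{w(\cdot,C_\Gamma\delta)>-\delta\}\subset\{w_0>0\}
\]
The level set flow preserves inclusions, so these relations persist when both times are shifted by the same amount. The claim follows from \eqref{eq:main}.
\end{proof}

Part (d) shows, for example, that a mean convex dumbbell or torus is followed through pinch-off and extinction with an error $O(\delta)$ in time.

The quantity $\delta$ in \eqref{eq:main} cannot be $o(h)$ uniformly in $w_0$. A spherical shell of radius one and thickness $ch$, with $c$ small, is erased by the first cleaning. Its middle sphere, on which $w=ch/2$, persists for a time of order one. We do not know whether the exponent $k/(k+2)$ is sharp for fixed $k$.

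\section{Estimate of the Condition Number}

Let $x_i$ be the Lagrange nodes of the active mesh and $p_i=\sum_{K\ni x_i}a_K$. Let $\widetilde A$ be the matrix of the form on the left of \eqref{eq:fem}, in the nodal basis scaled by $p_i^{-1/2}$.

\begin{thm}
At every time step, and for every position and shape of $\Gamma_h$, it holds
\begin{equation}
\kappa(\widetilde A)\lesssim\lambda^{-4}=h^{-4k/(k+2)}
\end{equation}
\end{thm}

\begin{proof}
Let $M(v)=\sum_ip_i|v(x_i)|^2$, which is the squared Euclidean norm of the scaled coefficients. We have $M(v)\sim\sum_Ka_K\|v\|_{L^\infty(K)}^2$. The term $j=0$ in \eqref{eq:stab} gives $s_h(v,v)\gtrsim\lambda^2M(v)$. Inverse inequalities and \eqref{eq:lambda} give
\[
(v,v)_{\Gamma_h}+s_h(v,v)\lesssim\big(1+\lambda^2(\lambda/h)^{2k}\big)M(v)\lesssim\lambda^{-2}M(v)
\]
The ratio of the two bounds is $\lambda^{-4}$.
\end{proof}

\section*{Appendix}

Exact transport subdivides the facets of $\Gamma_h$ in every step. We show here that the tolerance \eqref{eq:tol} allows their number to be kept below a fixed power of $h^{-1}$. The power is large, and the construction serves only to prove this bound.

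Let $E=\Phi_m(\Omega_h^m)$ and $\Pi=\Per(E)$. Let $u$ be the mollification of the indicator $\chi_E$ on a scale $\eta\le h/C$. Let $u_\eta$ be the piecewise linear interpolant of $u$ on a uniform simplicial mesh of size $\eta^2$. Then $0\le u_\eta\le1$. Since $|D^2u(x)|\lesssim\eta^{-d-1}\Per(E;B(x,\eta))$, we have
\[
\|\nabla(u-u_\eta)\|_{L^1}+\|u_\eta-\chi_E\|_{L^1}\lesssim\eta\Pi
\]
Therefore, for $\psi\ge0$,
\[
\int\psi|\nabla u_\eta|\le\int_{\partial E}\psi+C\eta\Pi\|\psi\|_{W^{1,\infty}}
\]
Let $q=\min(u_\eta,1-u_\eta)\le|u_\eta-\chi_E|$. Averaging over translations, we find a grid of cubes $R$ of side $\eta^{1/2}$ with $\sum_R\int_{\partial R}q\lesssim\eta^{1/2}\Pi$. With $E_c=\{u_\eta>c\}$, the coarea formula gives
\[
\int_0^1\Big(\Per(E_c;R)+\int_{\partial R}|\chi_{E_c}-\chi_{E_{1/2}}|\Big)dc=\int_R|\nabla u_\eta|+\int_{\partial R}q
\]
In each cube choose a generic level $c_R\in(0,1)$ at which the integrand does not exceed its mean, and set $\widehat\Omega=\bigcup_R(E_{c_R}\cap R)$. The area of $\widehat\Gamma$ on a face between two cubes is bounded by the sum of their two boundary terms. Hence
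\[
\int_{\widehat\Gamma}\psi\le\sum_R\Big(\sup_R\psi\Big)\Big(\int_R|\nabla u_\eta|+\int_{\partial R}q\Big)\le\int_{\partial E}\psi+C\eta^{1/2}\Pi\|\psi\|_{W^{1,\infty}}
\]
Moreover, $\widehat\Omega$ agrees with $E$ at distance larger than $C\eta$ from $\partial E$.

By Lemma \ref{lem:steps} and \eqref{eq:invsteps}, $\Pi$ and $\tau_m^{-1}$ are bounded by fixed powers of $h^{-1}$. Thus \eqref{eq:tol} holds with $\eta$ a fixed power of $h$. By Theorem \ref{thm:main} the domains stay in a fixed ball, so $\widehat\Omega$ is a polyhedron with $O(\eta^{-2d})$ facets. The cleaning cuts it by $O(h^{-d})$ further hyperplanes, which keeps the number of facets polynomial.

\end{document}
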